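\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Twisted $\mathscr{D}$-modules of finite rank]{Twisted $\mathscr{D}$-modules of finite rank\\ on moduli of abelian varieties}
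\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the twisted $\mathscr{D}$-modules of rank less than $2^{(g-4)(g+1)/2}$ on the moduli space of principally polarized abelian $g$-folds. All of them are built from coinvariants of symplectic fermions and from theta functions of even lattices. The main step is a Howe duality between the integral metaplectic group and the orthogonal groups of discriminant forms, together with an exhaustion theorem valid at all levels at once. We also classify the unitary systems of twisted $\mathscr{D}$-modules which satisfy factorization, and we determine the scalar Siegel modular forms of every singular weight and every level.
\end{abstract}

\maketitle

\section*{Introduction}

A vertex operator algebra with suitable finiteness and semisimplicity properties defines vector bundles of coinvariants on the moduli spaces of curves \cite{DGT}. These bundles are projectively flat, and their ranks grow at most exponentially with the genus. Building on the uniformization of Arbarello--De Concini \cite{ADC}, Tarasca \cite{T1} carried the construction of coinvariants over to the moduli space $\mathcal{A}_g$ of principally polarized abelian varieties. An admissible representation $V$ of the metaplectic algebra, of central charge $c$, gives a sheaf $\mathbb{V}(V)$ on $\mathcal{A}_g$ with an action of the Atiyah algebra $\frac c2\mathscr{F}_\Lambda$, where $\Lambda$ is the Hodge line bundle. The examples treated there have infinite rank. The problem of finding a counterpart of finite rank is raised in \cite[\S10.1]{T1} and again in \cite{T2}.

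However such a theory is constructed, its output is a \emph{twisted $\mathscr{D}$-module of finite rank}, that is, a holomorphic vector bundle on $\mathcal{A}_g$ with an action of $\frac c2\mathscr{F}_\Lambda$ for some $c\in\C$. Here we determine all of these objects, in a range of ranks far beyond exponential growth. We assume $g\geq3$ unless otherwise stated.

There are two sources of examples. The Fock space $V_m$ of $m$ pairs of symplectic fermions is an admissible metaplectic representation, and $\mathbb{V}(V_m)$ has rank $4^{mg}$ (Proposition \ref{prop:fermions}). A positive definite even lattice $\Gamma$ gives a bundle $\mathbb{T}_\Gamma$ of theta functions, of rank $|\Gamma^*/\Gamma|^g$ (\S\ref{sec:weil}). We show that nothing else occurs:

\begin{thm}\label{thm:main}
Let $g\geq5$. Every twisted $\mathscr{D}$-module on $\mathcal{A}_g$ of rank less than
\[
2^{(g-4)(g+1)/2}
\]
is a direct sum of irreducible ones, and each of these is a direct summand of
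$\mathbb{V}(V_m)\otimes\mathbb{T}_\Gamma\otimes\Lambda^{j}$ for some $m$, $\Gamma$, and $j\in\Z$.
Precisely, its monodromy is $U\otimes\Theta(D,\sigma)$ for a unique irreducible algebraic representation $U$ of $\Sp(2g,\C)$ and a unique pair $(D,\sigma)$ as in Theorem \ref{thm:howe}(ii).
\end{thm}

The representations $\Theta(D,\sigma)$ are defined as follows. Let $G_g$ be the metaplectic double cover of $\Sp(2g,\Z)$. A \emph{discriminant form} is a finite abelian group $D$ with a nondegenerate quadratic form $q\colon D\to\Q/\Z$. Write $r(D)$ for its minimal number of generators. The Weil representation $\omega_D$ of $G_g$ on $\C[D^g]$ commutes with the orthogonal group $\OO(D)$, and it contains a copy of $\omega_{H^\perp/H}$ for every isotropic subgroup $H\subset D$. Let $\omega_D^{\new}$ be the orthogonal complement of the copies with $H\neq0$. For an irreducible representation $\sigma$ of $\OO(D)$, set
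\begin{equation}\label{eq:Theta}
\Theta(D,\sigma):=\Hom_{\OO(D)}\left(\sigma,\,\omega_D^{\new}\right).
\end{equation}
Every representation of $G_g$ with finite image has a \emph{Howe rank} between $0$ and $g$, read off from its restriction to the group of translations (\S\ref{sec:spectrum}).

\begin{thm}\label{thm:howe}
\begin{enumerate}[(i)]
\item If $r(D)<g$, then $\Theta(D,\sigma)$ is irreducible of Howe rank $r(D)$, and it determines the pair $(D,\sigma)$ up to isometry.
\item Every irreducible representation of $G_g$ with finite image and Howe rank at most $g-4$ is isomorphic to some $\Theta(D,\sigma)$ with $r(D)\leq g-4$.
\item If $r(D)\leq g-4$, then, with an absolute implied constant,
\[
\dim\Theta(D,\sigma)=\frac{\dim\sigma}{|\OO(D)|}\,|D|^g\left(1+O\big(2^{\,r(D)-g}\big)\right).
\]
\end{enumerate}
\end{thm}

There is no restriction on the level, and the prime $2$ is allowed. In particular, for fixed $C$ and large $g$, the irreducible unitary representations of $G_g$ of dimension at most $C^g$ are exactly the $\Theta(D,\sigma)$ with $|D|\leq C$ (Corollary \ref{cor:exp}).

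When all dimensions $g$ are considered together, factorization forces the whole Weil representation to appear:

\begin{thm}\label{thm:fact}
For $g\geq1$, let $\mathscr{E}_g\neq0$ be twisted $\mathscr{D}$-modules of finite rank on $\mathcal{A}_g$, with unitary monodromy and a common central charge. Assume that the pull-back of $\mathscr{E}_{g+h}$ to $\mathcal{A}_g\times\mathcal{A}_h$ is isomorphic to $\mathscr{E}_g\boxtimes\mathscr{E}_h$ for all $g,h$. Then there are a unique discriminant form $D$ and a unique integer $a\geq1$ such that, for all $g$, the monodromy of $\mathscr{E}_g$ is the sum of $a^g$ copies of $\omega_D$.
\end{thm}

The same method applies to modular forms. For an integer $k\geq0$, let $\mathsf{M}_k$ be the space of scalar Siegel modular forms of degree $g$, weight $k/2$, and arbitrary level. For an even lattice $\Gamma$, let $\overline{D}_\Gamma$ be the group $\Gamma^*/\Gamma$ with the form $-\frac12|y|^2$. The \emph{level} of $\Gamma$ is the least positive integer annihilating this form.

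\begin{thm}\label{thm:singular}
For $k<g$, theta series give an isomorphism of $G_g$-modules
\[
\bigoplus_\Gamma\left(\omega^{\new}_{\overline{D}_\Gamma}\right)^{\Aut\Gamma}\xrightarrow{\ \cong\ }\mathsf{M}_k,
\]
where $\Gamma$ runs over the isometry classes of positive definite even lattices of rank $k$. The forms of level $M$ correspond to the summands with $\Gamma$ of level dividing $M$.
\end{thm}

The notion of rank is due to Howe \cite{H1}. Over local fields, the unitary representations of low rank were classified by Li \cite{Li}. Over finite fields of odd characteristic, the analogue of Theorem \ref{thm:howe}(i) is the eta correspondence of Gurevich--Howe \cite{GH}, who conjectured the analogue of part (ii); see \cite{GLT} for related results on characters of small degree. In that setting, the role of isotropic subspaces was found by Montealegre-Mora--Gross \cite{MG}. Weil representations in genus one were studied by Nobs--Wolfart \cite{NW}, and discriminant forms classify abelian Chern--Simons theories \cite{BM}. That singular modular forms are combinations of theta series goes back to Freitag and Howe \cite{Fr,H2}. To our knowledge, generators and relations at an arbitrary fixed level were known only for $g\geq2k$ \cite{Fr}.

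Our proof starts, as in \cite{H1,Li}, by restricting to a Heisenberg subgroup. Over $\Z$ we select a character of the translation group whose quadratic module has maximal \emph{order}, rather than maximal rank. This produces a map from $\omega_D$ to the given representation which commutes with the Siegel parabolic, and which almost commutes with one further copy of $G_1$. An averaging argument, in the spirit of the proofs of property (T) by Burger \cite{Bu} and Shalom \cite{Sh}, corrects it to an intertwining operator. The constants in this step depend neither on $g$ nor on the level.

\smallskip

The background is collected in \S\ref{sec:background}. In \S\ref{sec:spectrum} we study the spectrum of a representation. We prove Theorem \ref{thm:howe}(i) in \S\ref{sec:duality} and Theorem \ref{thm:howe}(ii)--(iii) in \S\ref{sec:exhaustion}. We deduce Theorems \ref{thm:main} and \ref{thm:fact} in \S\ref{sec:Dmod}, and we prove Theorem \ref{thm:singular} in \S\ref{sec:singular}. Some final remarks are in \S\ref{sec:final}.

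\section{Metaplectic groups and Weil representations}\label{sec:background}

Here we fix notation and translate twisted $\mathscr{D}$-modules into representations. We write $\ee(t):=\exp(2\pi it)$, and $e_1,\dots,e_g$ for the standard basis of $\Z^g$. Representations with finite image are finite-dimensional and are given an invariant Hermitian product.

\subsection{The integral metaplectic group}
Let $J(\gamma,\tau)$ be the usual determinant automorphy factor on the Siegel upper half-space $\mathcal{H}_g$. The group $G_g$ consists of the pairs $(\gamma,\varphi)$ with $\gamma\in\Sp(2g,\Z)$ and $\varphi$ a holomorphic square root of $J(\gamma,\cdot)$. Let $z:=(1,-1)$. For an integral symmetric matrix $S$ and for $A\in\SL_g(\Z)$, set
\[
n(S):=\left(\begin{pmatrix}1&S\\0&1\end{pmatrix},1\right),\qquad
m(A):=\left(\begin{pmatrix}A&0\\0&{}^tA^{-1}\end{pmatrix},1\right).
\]
Let $N_g$ be the group of all $n(S)$, and let $P$ be the group generated by $N_g$ and all $m(A)$. One has $m(A)\,n(S)\,m(A)^{-1}=n(AS\,{}^tA)$.

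For $g=r+s$, the first $r$ and the last $s$ coordinates give commuting subgroups $G_r$ and $G_s$ of $G_g$. The subgroup $G_1\subset G_g$ will refer to the last coordinate. Let $w_j$ be the lift of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the $j$-th coordinate with $\varphi=\sqrt{\tau_{jj}}$.

Every lift of this matrix has fourth power $z$, so the cover does not split. As $\Sp(2s,\Z)$ is generated by conjugates of translations, it follows that
\begin{equation}\label{eq:normalclosure}
\text{the normal closure of $N_s$ in $G_s$ is $G_s$, for all $s\geq1$.}
\end{equation}
Similarly, $G_g$ is perfect for $g\geq3$, since $\Sp(2g,\Z)$ is.

We use the following classical results, valid for $g\geq3$.
\begin{enumerate}[(a)]
\item Every finite index subgroup of $\SL_g(\Z)$ or of $\Sp(2g,\Z)$ contains a principal congruence subgroup \cite{BMS,Me}.
\item Every finite-dimensional complex representation of a finite index subgroup of $\Sp(2g,\Z)$ agrees with an algebraic representation of $\Sp(2g,\C)$ on a smaller finite index subgroup \cite[\S16]{BMS}, \cite{Ma}.
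\item In the preimage $\widehat{G}_g$ of $\Sp(2g,\Z)$ in the universal cover of $\Sp(2g,\R)$, every finite index subgroup contains the kernel of $\widehat{G}_g\to G_g$ \cite{De}.
\end{enumerate}

\subsection{Monodromy}
We work on the analytic stack $\mathcal{A}_g=[\mathcal{H}_g/\Sp(2g,\Z)]$.

\begin{proposition}\label{prop:monodromy}
A nonzero twisted $\mathscr{D}$-module of finite rank on $\mathcal{A}_g$ has central charge $c\in\Z$. Those of central charge $c$ are equivalent to the finite-dimensional representations of $G_g$ on which $z$ acts as $(-1)^c$. These are semisimple. Each irreducible one is uniquely of the form $U\otimes\pi$, with $U$ irreducible algebraic and $\pi$ irreducible with finite image.
\end{proposition}

\begin{proof}
On $\mathcal{H}_g$ the bundle $\Lambda$ is trivial, with automorphy factor $J$, and an action of $\frac c2\mathscr{F}_\Lambda$ becomes a flat connection. An element of $\widehat{G}_g$ is a matrix $\gamma$ with a logarithm of $J(\gamma,\cdot)$. In a flat frame, the descent datum to $\mathcal{A}_g$ is therefore $J^{c/2}\rho$, for a representation $\rho$ of $\widehat{G}_g$ on which $(1,2\pi i)$ acts as $\ee(-c/2)$. The image of $\rho$ is residually finite by Malcev's theorem. By (c), $\rho$ factors through $G_g$, and $c\in\Z$.

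The kernel of a Weil representation of odd signature (\S\ref{sec:weil}) has finite index in $G_g$ and embeds in $\Sp(2g,\Z)$. By (b), $\rho$ thus agrees with an algebraic representation $\rho_a$ on a normal subgroup $G'\subset G_g$ of finite index. For $\gamma\in G_g$, the operator $\rho_a(\gamma)^{-1}\rho(\gamma)$ commutes with $\rho_a(G')$, hence with $\rho_a(\Sp(2g,\C))$ by Zariski density. So $\rho$ is the restriction of a representation of $\Sp(2g,\C)\times G_g/G'$. This gives semisimplicity and the decomposition $U\otimes\pi$. The factor $U$ is determined by restriction to a small enough $G'$, and then $\pi=\Hom_{G'}(U,\rho)$.
\end{proof}

\subsection{Weil representations}\label{sec:weil}
Let $(D,q)$ be a discriminant form, with bilinear form $b(x,y):=q(x+y)-q(x)-q(y)$. We identify $D^g$ with $\Hom(\Z^g,D)$. For $x\in D^g$, let $\delta_x$ be the corresponding basis vector of $\C[D^g]$. The \emph{Weil representation} $\omega_D$ \cite{We} is the unitary representation of $G_g$, with finite image, given by
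\begin{equation}\label{eq:weil}
\begin{split}
n(v\,{}^tv)\,\delta_x&=\ee\big(q(x(v))\big)\,\delta_x\qquad\text{for $v\in\Z^g$},\\
m(A)\,\delta_x&=\delta_{x\circ A^{-1}},\\
w_j\,\delta_x&=\frac{\ee(-\sign(D)/8)}{\sqrt{|D|}}\sum_{y\in D}\ee\big(-b(x_j,y)\big)\,\delta_{(x_1,\dots,x_{j-1},y,x_{j+1},\dots,x_g)}.
\end{split}
\end{equation}
Here $z$ acts as $(-1)^{\sign(D)}$. The subgroup $G_s$ acts on the last $s$ variables by the Weil representation of genus $s$.

A subgroup $H\subset D$ is \emph{isotropic} if $q(H)=0$. In this case, sending an element of $(H^\perp/H)^g$ to the indicator function of the corresponding coset of $H^g$ defines a $G_g$-equivariant injection
\[
\iota_H\colon\omega_{H^\perp/H}\hookrightarrow\omega_D.
\]
The \emph{old part} of $\omega_D$ is the sum of the images of the $\iota_H$ with $H\neq0$. Its orthogonal complement is $\omega_D^{\new}$.

Every $D$ is of the form $(\Gamma^*/\Gamma,\frac12|y|^2)$ for a positive definite even lattice $\Gamma$ \cite{Ni}. We let $\mathbb{T}_\Gamma$ be the twisted $\mathscr{D}$-module with monodromy $\omega_D$ and central charge $\operatorname{rank}\Gamma$. The vector-valued theta series of $\Gamma$ is a global section of $\mathbb{T}_\Gamma$.

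\subsection{Generating tuples}
For an abelian group $E$, let $X_g(E)$ be the set of surjections $\Z^g\to E$.

\begin{lemma}\label{lem:transitive}
Let $E$ be finite or free, and generated by fewer than $g$ elements. Then $\SL_g(\Z)$ acts transitively on $X_g(E)$.
\end{lemma}

\begin{proof}
Fix a minimal system of generators of $E$, and let $x\in X_g(E)$. If $E$ is free, lift the generators along $x$ and complete the lifts to a basis by elements of $\ker x$. Changing the sign of the last vector if needed, this basis has determinant $1$.

If $E$ is finite of exponent $M$, do the same over each local factor of $\Z/M$, using Nakayama's lemma, and rescale the last vector by a unit. Then use the surjectivity of $\SL_g(\Z)\to\SL_g(\Z/M)$.
\end{proof}

For $D$ finite, with $r_p:=\dim_{\mathbb{F}_p}D/pD$, one has
\begin{equation}\label{eq:count}
|X_g(D)|=|D|^g\prod_p\prod_{i=0}^{r_p-1}\left(1-p^{i-g}\right).
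\end{equation}
Let $X_g'(D):=X_{g-1}(D)\times D\subset X_g(D)$. For $r(D)\leq g-2$, it follows that
\begin{equation}\label{eq:ratio}
\frac{|X_g'(D)|}{|X_g(D)|}=\prod_p\frac{1-p^{r_p-g}}{1-p^{-g}}\geq\frac1{\zeta(g-r(D))}.
\end{equation}
For $r(D)\leq g-4$, this ratio is at least $1/\zeta(4)>0.92$.

\section{The spectrum of a representation}\label{sec:spectrum}

Here we restrict a representation $\pi$ of $G_g$ with finite image to $N_g$, and we study the largest characters which occur. In this section $\pi$ may be reducible.

\subsection{Order and Howe rank}
The characters of finite order of $N_g$ correspond to the quadratic forms $Q\colon\Z^g\to\Q/\Z$, via $n(v\,{}^tv)\mapsto\ee(Q(v))$. Let $\pi[Q]$ be the eigenspace for $Q$. The \emph{spectrum} of $\pi$ is the set of $Q$ with $\pi[Q]\neq0$. It is stable under $\SL_g(\Z)$, since $m(A)\,\pi[Q]=\pi[Q\circ A^{-1}]$.

For a form $Q$ with bilinear form $B$, set
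\[
\rad Q:=\{v\in\Z^g: Q(v)=0,\ B(v,\cdot)=0\},\qquad D_Q:=\Z^g/\rad Q.
\]
The form $Q$ descends to $D_Q$, where its bilinear form may still be degenerate. We call $|Q|:=|D_Q|$ the \emph{order} of $Q$, and we set $r(Q):=r(D_Q)$. The \emph{Howe rank} of $\pi$ is the maximum of $r(Q)$ over the spectrum. A \emph{top form} of $\pi$ is a form of maximal order in the spectrum.

The vector $\delta_x\in\omega_D$ is an eigenvector for the form $q\circ x$.

\begin{lemma}\label{lem:order}
Let $D$ be a discriminant form and $x\in D^g$.
\begin{enumerate}[(i)]
\item The group $D_{q\circ x}$ is a subquotient of $D$. One has $|q\circ x|=|D|$ if and only if $x\in X_g(D)$, and then $D_{q\circ x}$ is isometric to $D$.
\item If $x_1,\dots,x_{g-1}$ generate a nondegenerate subgroup $E\neq D$, then there is $y\in D$ with $|q\circ(x_1,\dots,x_{g-1},y)|>|E|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds since $\ker x\subset\rad(q\circ x)$, with equality if $x$ is onto. For (ii), the subgroup $E^\perp$ is nonzero and nondegenerate, so it contains some $y$ with $q(y)\neq0$. The module of the resulting form is the direct sum of $E$ and a nonzero cyclic group.
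\end{proof}

\subsection{Dimension bounds the Howe rank}

\begin{lemma}\label{lem:orbit}
Let $1\leq k\leq g-2$. If $\dim\pi<2^{k(2g-k-3)/2}$, then the Howe rank of $\pi$ is at most $k$.
\end{lemma}

\begin{proof}
Let $Q$ be a form with $r(Q)\geq k+1$. It is enough to show that its bilinear form $B$ has at least $2^{k(2g-k-3)/2}$ translates under $\SL_g(\Z)$.

On $\ker B$ the form $Q$ is additive with values in $\frac12\Z/\Z$. Hence $\Z^g/\ker B$ needs at least $k$ generators, and so does its $p$-primary part for some prime $p$. Replace $B$ by its $p$-primary component, and lift it to a $\Q_p$-valued symmetric form on $\Z_p^g$. This has an orthogonal splitting into blocks of rank one or two, each of which is zero or $p^a$ times a unimodular form. The blocks with $a<0$ have total rank at least $k$, and we list them first. Rescale one basis vector by a unit and approximate the change of basis in $\SL_g(\Z)$. We may then assume that the standard basis is adapted to the splitting. The restriction $B_j$ of $B$ to $\Z^j$ now satisfies
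\[
|\Z^j/\ker B_j|\geq2^{\min(j-1,k)}.
\]

Consider the matrices $A$ with $Ae_1=e_1$ and $Ae_{j+1}=e_{j+1}+y_j$, where $y_j$ runs over a fixed set of representatives of $\Z^j/\ker B_j$. The vectors $Ae_1,\dots,Ae_j$ form a basis of $\Z^j$. Thus, once $y_1,\dots,y_{j-1}$ are known, the values $B(Ae_i,Ae_{j+1})$ for $i\leq j$ determine $y_j$. So the forms $B\circ A$ are distinct. We conclude since $\sum_{j=1}^{g-1}\min(j-1,k)=k(2g-k-3)/2$.
\end{proof}

\subsection{Top forms and Heisenberg groups}
Let $g=r+s$ with $s\geq1$. Let $Q$ be a top form of $\pi$ with $e_{r+1},\dots,e_g\in\rad Q$. By Lemma \ref{lem:transitive}, any top form with $r(Q)\leq r$ can be moved to this position. Write $(D,q)$ for $D_Q$, and $(x,0)\in D^r\times D^s$ for the projection $\Z^g\to D$.

Let $W\subset\pi$ be the eigenspace of $N_r$ for the form $Q_0:=Q|_{\Z^r}$. It is stable under $N_g$ and $G_s$. It is also stable under
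\[
u_j(v):=n(v\,{}^te_j+e_j\,{}^tv)\quad\text{and}\quad u_j'(v):=m(1+v\,{}^te_j),\qquad\text{for $v\in\Z^r$, $j>r$},
\]
since these elements commute with $N_r$.

\begin{proposition}\label{prop:top}
\begin{enumerate}[(i)]
\item The form $q$ on $D$ is nondegenerate.
\item If $x(v)=0$, then $u_j'(v)$ acts trivially on $W$ for all $j>r$.
\item Let $\Omega:=\C[\{x\}\times D^s]\subset\omega_D$. There is a $G_s$-equivariant isomorphism
\[
\Phi\colon\Omega\otimes\pi[Q]\to W,\qquad
\delta_{(x,y)}\otimes w\mapsto\prod_{j>r}u_j'(-\tilde y_j)\,w,
\]
where $G_s$ acts trivially on the factor $\pi[Q]$. Here $y=(y_j)_{j>r}$, and $\tilde y_j\in\Z^r$ is any lift of $y_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q'$ be a form occurring in $W$, so that $Q'|_{\Z^r}=Q_0$. Since $\Z^r\cap\rad Q'\subset\rad Q_0$, the image of $\Z^r$ in $D_{Q'}$ surjects onto $D$. As $|Q|$ is maximal, this image is all of $D_{Q'}$ and maps isomorphically onto $D$. Hence
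\begin{equation}\label{eq:formsinW}
Q'=q\circ(x,y)\qquad\text{for some $y\in D^s$.}
\end{equation}
On $\pi[Q']$ the element $u_j(v)$ acts as $\ee(b(x(v),y_j))$.

The elements $u_j(v)$ and $u_j'(v)$ lie on unipotent one-parameter subgroups of the real metaplectic group. So their conjugates can be computed in the symplectic group. In particular, $w_j\,u_j(v)\,w_j^{-1}=u_j'(\pm v)$. Also, $G_s$ normalizes the group $\mathcal{U}$ generated by $N_r$ and all $u_j(v)$, $u_j'(v)$.

Suppose $b(x(v),\cdot)=0$. Then $u_j(v)$ acts trivially on $W$. Since $w_j$ preserves $W$, so does $u_j'(v)$. This proves (ii). Moreover, $u_j'(v)$ then preserves $\pi[Q]$, which gives $Q(v)=Q(e_j-v)=Q(e_j)=0$. Thus $v\in\rad Q$ and $x(v)=0$. This proves (i).

By (ii), the map $\Phi$ is well defined. It sends $\delta_{(x,y)}\otimes\pi[Q]$ isomorphically onto $\pi[q\circ(x,y)]$. By (i), these forms are distinct for distinct $y$, so $\Phi$ is bijective by \eqref{eq:formsinW}. It commutes with $N_g$ and with $\mathcal{U}$, both acting on the factor $\Omega$ alone.

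The group $\mathcal{U}$ acts irreducibly on $\Omega$, since it contains all translations and all multiplications by characters of $D^s$. By Schur's lemma, $\Phi$ transports the action of $G_s$ on $W$ to $\omega_D\otimes\kappa$, for some representation $\kappa$ of $G_s$ on $\pi[Q]$. As $\Phi$ commutes with $N_s$, the representation $\kappa$ is trivial on $N_s$. Hence it is trivial by \eqref{eq:normalclosure}.
\end{proof}

\subsection{The stabilizer of a top form}
For a top form $Q$, the group
\[
K_Q:=\{A\in\SL_g(\Z):(A-1)\Z^g\subset\rad Q\}
\]
acts on $\pi[Q]$ via $m$. Let $K_Q^0$ be the kernel of this action. We write $E_{ij}(a):=1+a\,e_i\,{}^te_j$ for the elementary matrices.

\begin{lemma}\label{lem:K}
\begin{enumerate}[(i)]
\item If $e_g\in\rad Q$, then $K_Q=\Sigma\cdot K_Q^0$, where $\Sigma$ is generated by the $E_{gi}(1)$ for $i<g$.
\item If $r(Q)\leq g-2$, then $K_Q=K_Q^0$.
\end{enumerate}
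\end{lemma}

\begin{proof}
For (i), change the basis of $\Z^{g-1}$ so that $\rad Q=\bigoplus_id_i\Z e_i$, with $d_g=1$. Then $A\in K_Q$ means that the $i$-th row of $A-1$ is divisible by $d_i$ for all $i$. Since $K_Q^0$ is normal, $\Sigma K_Q^0$ is a subgroup of $K_Q$. By Proposition \ref{prop:top}(ii), one has $E_{ig}(d_i)\in K_Q^0$. Hence $\Sigma K_Q^0$ contains $E_{ij}(d_i)$ for all $i\neq j$, as $E_{ij}(d_i)=[E_{ig}(d_i),E_{gj}(1)]$ for $i,j<g$.

By the congruence subgroup property, $K_Q^0$ contains a principal congruence subgroup. So it is enough to reduce a matrix $A\in K_Q$ to the identity over each ring $\Z/p^a$, by adding multiples of $d_i$ times other rows to the $i$-th row.

Some entry of the first column is a unit. Since $d_g=1$, we can make the last entry a unit. Using the last row, we make the other entries of the first column equal to $1,0,\dots,0$. Using the first row, we then clear the last entry. By induction on $g$, we reduce the lower right block to the identity; the induction ends at a $1\times1$ block of determinant $1$. The remaining entries of the first row are multiples of $d_1$ and can be cleared. This proves (i).

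For (ii), we may assume $e_{g-1},e_g\in\rad Q$. Proposition \ref{prop:top}(ii) with $s=1$, applied with the last two coordinates exchanged, gives $E_{g,g-1}(1)\in K_Q^0$. For $i<g-1$, one has $E_{g-1,i}(1)\in K_Q$. Hence $E_{gi}(1)=[E_{g,g-1}(1),E_{g-1,i}(1)]$ lies in $K_Q^0$. Thus $\Sigma\subset K_Q^0$.
\end{proof}

\section{Howe duality for discriminant forms}\label{sec:duality}

In this section $D$ is a discriminant form with $r(D)<g$. We first characterize the old part of $\omega_D$ by its spectrum, and then we decompose the new part.

\subsection{The old part}

\begin{proposition}\label{prop:old}
An irreducible subrepresentation of $\omega_D$ lies in the old part if and only if all forms in its spectrum have order less than $|D|$.
\end{proposition}

\begin{proof}
The condition is necessary by Lemma \ref{lem:order}(i). Conversely, let $\pi\subset\omega_D$ be irreducible, with a top form $Q$ such that $|Q|<|D|$. Let $\mathcal{W}$ be the sum of all subrepresentations of $\omega_D$ whose spectrum consists of forms of order at most $|Q|$. Then $Q$ is a top form of $\mathcal{W}$ and $r(Q)<g$. So $D_Q$ is nondegenerate by Proposition \ref{prop:top}(i). It is enough to show that $\mathcal{W}[Q]$ lies in the old part.

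View a nonzero $f\in\mathcal{W}[Q]$ as a function on $D^g$. It is supported on tuples $\xi$ with $q\circ\xi=Q$. For such $\xi$, set
\[
H_\xi:=\xi(\rad Q),\qquad E_\xi:=\xi(\Z^g).
\]
Then $H_\xi$ is isotropic, $E_\xi\subset H_\xi^\perp$, and $E_\xi/H_\xi\cong D_Q$. Choose $\xi$ in the support of $f$ with $|H_\xi|$ maximal, and write $H:=H_\xi$ and $E:=E_\xi$. After a change of basis of $\Z^g$, we may assume $\xi_g=0$.

Every $\xi'\in\xi+H^g$ satisfies $q\circ\xi'=Q$ and $H_{\xi'}\subset H$. We claim that
\begin{equation}\label{eq:constant}
f(\xi')=f(\xi)\qquad\text{if $\xi'\in\xi+H^g$ and $H_{\xi'}=H$.}
\end{equation}
Indeed, in this case $E_{\xi'}=E$, so $\xi'=\xi\circ A$ for some $A\in\SL_g(\Z)$ by Lemma \ref{lem:transitive}. Since $\xi'\equiv\xi$ modulo $H$, one has $A\in K_Q$. The group $\Sigma$ fixes $\xi$, as $\xi_g=0$, and $K_Q^0$ fixes $f$. So \eqref{eq:constant} follows from Lemma \ref{lem:K}(i) applied to $\mathcal{W}$.

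Next we show that $E=H^\perp$. For $y\in D$, let $\xi^y:=(\xi_1,\dots,\xi_{g-1},y)$. If $f(\xi^y)\neq0$, then $H_{\xi^y}=H+\Z y$, so $y\in H$ by maximality. Together with \eqref{eq:constant}, this shows that $y\mapsto f(\xi^y)$ is a nonzero multiple of the indicator function of $H$. Its Fourier transform is nonzero at every point of $H^\perp$. Since $w_gf\in\mathcal{W}$, the form $q\circ\xi^y$ is in the spectrum of $\mathcal{W}$ for all $y\in H^\perp$. All these forms thus have order at most $|E/H|$. Lemma \ref{lem:order}(ii), applied to $H^\perp/H$, gives $E=H^\perp$.

Therefore $|H^\perp/H|=|Q|$, and in particular $H\neq0$. The indicator function of $\xi+H^g$ is in the image of $\iota_H$, so it lies both in $\mathcal{W}[Q]$ and in the old part. Subtract $f(\xi)$ times this function from $f$. By \eqref{eq:constant}, this removes $\xi$ from the support and adds only tuples $\xi'$ with $|H_{\xi'}|<|H|$. After finitely many such steps we reach zero.
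\end{proof}

\subsection{The new part}

\begin{proof}[Proof of Theorem \ref{thm:howe}(i)]
Write $X:=X_g(D)$. By Lemma \ref{lem:order}(i), the space $\C[X]$ is the sum of the eigenspaces $\omega_D[Q]$ with $|Q|=|D|$. By Proposition \ref{prop:old}, it is contained in $\omega_D^{\new}$, and it meets every nonzero subrepresentation of $\omega_D^{\new}$ nontrivially.

The group $\OO(D)$ acts freely on $X$, and two elements $x,x'\in X$ lie in the same orbit if and only if $q\circ x=q\circ x'$. An endomorphism of $\C[X]$ commuting with $N_g$ thus sends $\delta_x$ into $\C[\OO(D)]\,\delta_x$. If it commutes with $P$, it is determined by the image of a single $\delta_x$, by Lemma \ref{lem:transitive}. Hence $\End_P(\C[X])=\C[\OO(D)]$. It follows that the spaces
\[
\tau_\sigma:=\Hom_{\OO(D)}(\sigma,\C[X])\subset\Theta(D,\sigma)
\]
are nonzero, irreducible, and pairwise non-isomorphic as $P$-modules.

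Every nonzero $G_g$-submodule of $\Theta(D,\sigma)$ meets $\tau_\sigma$ nontrivially, hence contains it. As $\Theta(D,\sigma)$ is semisimple, it is irreducible. By Lemma \ref{lem:order}(i), its Howe rank is $r(D)$, and $D$ is isometric to $D_Q$ for any top form $Q$. Finally, $\tau_\sigma$ is the sum of the eigenspaces of the top forms, and it determines $\sigma$.
\end{proof}

\section{Exhaustion}\label{sec:exhaustion}

Here we show that a vector fixed by $P$ and almost fixed by $G_1$ is close to an invariant vector. We apply this twice, to complete the proof of Theorem \ref{thm:howe}.

\subsection{A uniform averaging lemma}

\begin{lemma}\label{lem:average}
Consider a unitary representation of $\Sp(2g,\Z)$ with finite image. Let $t$ be a vector fixed by $P$. Suppose that $t=t'+t''$, where $t'$ is fixed by $G_1$ and $t''$ is orthogonal to $t'$. Then the projection $t^{\mathrm{inv}}$ of $t$ to the invariant vectors satisfies
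\[
\|t^{\mathrm{inv}}\|^2\geq\|t'\|^2-8\,\|t''\|^2.
\]
\end{lemma}

\begin{proof}
The representation factors through $G:=\Sp(2g,\Z/M)$ for some $M$. Let $\overline{P}\subset G$ be the full Siegel parabolic subgroup, and let $N^-$ be the opposite unipotent radical, with elements $n^-(S)$. The group $\overline{P}$ is the product of the image of $P$, which is normal in it, with the diagonal torus of the image of $G_1$. Average $t$ over this torus. We obtain a vector $\bar t=t'+\bar t''$ fixed by $\overline{P}$, with $\bar t''\perp t'$ and $\|\bar t''\|\leq\|t''\|$. It has the same invariant part as $t$.

Decompose $\bar t=\sum_R\bar t_R$ into eigenvectors of $N^-$. Here $R$ runs over quadratic forms, and $n^-(v\,{}^tv)$ acts on $\bar t_R$ as $\ee(R(v))$. The element $n^-(e_g\,{}^te_g)$ comes from $G_1$, so it fixes $t'$. Hence
\begin{equation}\label{eq:tail}
\sum_{R:\,R(v)\neq0}\|\bar t_R\|^2\leq\|t''\|^2
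\end{equation}
for $v=e_g$. Since $\bar t$ is fixed by $\SL_g(\Z)$, the same holds for all primitive $v$, and thus for all $v\in\{0,1\}^g$.

A nonzero form $R$ is nonzero on at least a quarter of $\{0,1\}^g$. Indeed, suppose its bilinear form is nonzero on some pair $e_i\neq e_j$. Then $R$ cannot vanish on all four vertices of a square in the directions $e_i,e_j$. If there is no such pair, then $R(v)=\sum_iv_iR(e_i)$ on the cube. In that case, $R$ cannot vanish at both ends of an edge in a direction $e_i$ with $R(e_i)\neq0$.

Averaging \eqref{eq:tail} over the cube now gives $\sum_{R\neq0}\|\bar t_R\|^2\leq4\|t''\|^2$. Therefore
\begin{equation}\label{eq:positive}
\operatorname{Re}\langle\gamma\bar t,\bar t\,\rangle\geq\|\bar t\|^2-2\sum_{R\neq0}\|\bar t_R\|^2\geq\|t'\|^2-8\,\|t''\|^2
\end{equation}
for all $\gamma\in N^-$, and hence for all $\gamma\in\overline{P}N^-\overline{P}$.

This set is all of $G$. Indeed, over any field, two Lagrangians can be written as $\langle a_1,\dots,a_g\rangle$ and $\langle a_1,\dots,a_k,b_{k+1},\dots,b_g\rangle$ in a symplectic basis. They have the common Lagrangian complement $\langle b_1,\dots,b_k,a_{k+1}+b_{k+1},\dots,a_g+b_g\rangle$. Given $\gamma\in G$, this provides a symmetric $S$ modulo each prime $p\mid M$ such that the upper left block of $n(S)\gamma$ is invertible modulo $p$. By the Chinese remainder theorem one $S$ works for all $p\mid M$, and then $n(S)\gamma\in N^-\overline{P}$.

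The statement follows by averaging \eqref{eq:positive} over $G$.
\end{proof}

\subsection{Construction of an intertwining operator}

\begin{proof}[Proof of Theorem \ref{thm:howe}(ii)]
Let $\pi$ be irreducible with finite image and Howe rank at most $g-4$. Choose a top form $Q$ and a unit vector $w\in\pi[Q]$. By Proposition \ref{prop:top}(i), $D:=D_Q$ is a discriminant form. Let $x\colon\Z^g\to D$ be the projection, and write $X:=X_g(D)$ and $X':=X_g'(D)$.

Define a linear map $t\colon\omega_D\to\pi$ by
\[
t(\delta_{x\circ A^{-1}}):=m(A)\,w\quad\text{for $A\in\SL_g(\Z)$},\qquad
t(\delta_\xi):=0\quad\text{for $\xi\notin X$}.
\]
The orbit of $x$ is $X$ and its stabilizer is $K_Q$. So $t$ is well defined by Lemma \ref{lem:K}(ii). It commutes with $P$.

Let $t'$ agree with $t$ on $\C[X']$ and vanish on the other basis vectors. We claim that $t'$ commutes with $G_1$. As a $G_1$-module, $\omega_D$ is the direct sum of the spaces $\C[\{x'\}\times D]$ for $x'\in D^{g-1}$. If $x'$ does not generate $D$, then $t'$ vanishes on this space. If $x'$ generates $D$, apply Proposition \ref{prop:top}(iii) with $s=1$ to the top form $q\circ(x',0)$. Since $t$ commutes with $P$, its restriction to this space is $\Phi(\,\cdot\otimes t(\delta_{(x',0)}))$, which is $G_1$-equivariant. This proves the claim.

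The element $z\in G_1$ acts on $\Hom(\omega_D,\pi)$ as a scalar and fixes $t'\neq0$. So $\Hom(\omega_D,\pi)$ is a representation of $\Sp(2g,\Z)$. In the Hilbert--Schmidt norm, $t'':=t-t'$ is orthogonal to $t'$, and
\[
\|t'\|^2=|X'|,\qquad\|t''\|^2=|X|-|X'|.
\]
By \eqref{eq:ratio}, one has $|X'|>\frac89|X|$. Lemma \ref{lem:average} then gives a nonzero $G_g$-equivariant map $\omega_D\to\pi$.

Thus $\pi$ is a constituent of $\omega_D$. Its spectrum contains a form of order $|D|$, so it does not occur in the old part. Hence it occurs in $\omega_D^{\new}=\bigoplus_\sigma\sigma\otimes\Theta(D,\sigma)$, and we conclude by part (i).
\end{proof}

\subsection{Dimensions}

\begin{proof}[Proof of Theorem \ref{thm:howe}(iii)]
Let $\pi:=\Theta(D,\sigma)$, let $X$ and $X'$ be as above, and set $\epsilon:=1-|X'|/|X|$. Let $t\in\End(\pi)$ be the orthogonal projection onto $\tau_\sigma$, and let $t'$ be the one onto $\Hom_{\OO(D)}(\sigma,\C[X'])$. These commute with $P$ and $G_1$, respectively. Since $\OO(D)$ acts freely on $X$, their ranks are
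\[
d:=\frac{\dim\sigma}{|\OO(D)|}\,|X|\qquad\text{and}\qquad(1-\epsilon)\,d.
\]
By Schur's lemma, $t^{\mathrm{inv}}$ is the scalar $d/\dim\pi$. So Lemma \ref{lem:average} gives $d^2/\dim\pi\geq(1-9\epsilon)\,d$, that is,
\begin{equation}\label{eq:dim}
d\leq\dim\pi\leq\frac{d}{1-9\epsilon}.
\end{equation}
By \eqref{eq:ratio}, one has $\epsilon<0.08$ and $\epsilon=O(2^{r(D)-g})$. By \eqref{eq:count}, one has $|X|=|D|^g(1+O(2^{r(D)-g}))$. The statement follows.
\end{proof}

\begin{corollary}\label{cor:exp}
Fix $C\geq1$. For all large $g$, the irreducible unitary representations of $G_g$ of dimension at most $C^g$ are exactly the $\Theta(D,\sigma)$ with $|D|\leq C$.
\end{corollary}

\begin{proof}
Clearly $\dim\Theta(D,\sigma)\leq|D|^g$. Conversely, let $\pi$ be irreducible and unitary, with $\dim\pi\leq C^g$. It has finite image by Proposition \ref{prop:monodromy}, since a nontrivial algebraic factor would give nontrivial unipotent operators.

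Fix $k$ with $2^k>C$. For large $g$, Lemma \ref{lem:orbit} and Theorem \ref{thm:howe} give $\pi\cong\Theta(D,\sigma)$ with $r(D)\leq k$. Since $|\OO(D)|\leq|D|^k$, \eqref{eq:count} and \eqref{eq:dim} give $|D|^{g-k}\leq2C^g$. As $|D|$ is an integer, this forces $|D|\leq C$ for large $g$.
\end{proof}

\section{Twisted $\mathscr{D}$-modules of finite rank}\label{sec:Dmod}

Here we realize the algebraic factor in Proposition \ref{prop:monodromy} by metaplectic coinvariants. We then prove Theorems \ref{thm:main} and \ref{thm:fact}.

\subsection{Coinvariants of symplectic fermions}
In this subsection we use the notation of \cite{T1}. Thus $H'=H_-\oplus H_+'$ is the symplectic space of Laurent series without constant term, with topological basis $b_i$. A point of the Arbarello--De Concini space $\widehat{\mathcal{A}}_g$ is a triple $(Z,F,L)$. Here $Z$ is a Lagrangian complement of $H_+'$, the subspace $F\subset Z$ has codimension $g$, and $L$ is a lattice in $F^\perp/F$. The coinvariants of $V$ at this point are $V/\mathfrak{sp}_F(H')V$.

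Let $(E,\varepsilon)$ be a symplectic vector space with symplectic basis $u_1,v_1,\dots,u_m,v_m$. The space $H'\otimes E$ has a Clifford algebra, with relations
\[
\{f\otimes u,\,h\otimes v\}=\langle f,h\rangle\,\varepsilon(u,v).
\]
Let $V_m$ be its Fock module, generated by a vacuum vector annihilated by $H_+'\otimes E$. For each $Z$, one has $V_m\cong\bigwedge(Z\otimes E)$.

\begin{proposition}\label{prop:fermions}
The space $V_m$ is an admissible $\mathfrak{mp}(H')$-representation of central charge $-2m$. The sheaf $\mathbb{V}(V_m)$ has rank $4^{mg}$, and its monodromy is $\left(\bigwedge\C^{2g}\right)^{\otimes m}$.
\end{proposition}

\begin{proof}
For $f,h\in H'$, consider the operator
\[
S(f,h):=\sum_{i=1}^m\big((f\otimes v_i)(h\otimes u_i)-(f\otimes u_i)(h\otimes v_i)\big).
\]
The Clifford relations give
\begin{equation}\label{eq:S}
\begin{split}
[S(f,h),\,k\otimes u]&=\big(\langle f,k\rangle h+\langle h,k\rangle f\big)\otimes u,\\
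S(f,h)-S(h,f)&=-2m\,\langle f,h\rangle.
\end{split}
\end{equation}
Hence $fh\mapsto S(f,h)$ and $\mathbf{1}\mapsto-2m$ define a continuous action of $\mathfrak{mp}(H')$. As in the bosonic case \cite[Lemma 7.3]{T1}, the group $\mathbb{S}\mathrm{p}^+(H')$ acts compatibly, through automorphisms of the Clifford algebra and fixing the vacuum.

By \cite[Prop.~5.4]{T1}, the algebra $\mathfrak{sp}_F(H')$ acts through the $S(f,h)$ with $f\in F$. So $\mathfrak{sp}_F(H')V_m\subset(F\otimes E)V_m$. Conversely, for $y\in V_m$ and $n\gg0$, \eqref{eq:S} gives
\[
S(f,b_n)\,(b_{-n}\otimes u)\,y=n\,(f\otimes u)\,y.
\]
Thus the space of coinvariants is $\bigwedge(Z/F\otimes E)$, of dimension $4^{mg}$. The group $\mathbb{S}\mathrm{p}^+_F(H')$ acts trivially on $Z/F$, hence on this space. So $V_m$ is admissible.

Clifford multiplication by $F^\perp\otimes E$ descends to the coinvariants. It identifies their endomorphism algebra with the Clifford algebra of $(F^\perp/F)\otimes E$, since the latter is simple of dimension $16^{mg}$.

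The twisted connection is induced by the diagonal action of $\mathfrak{mp}(H')$ on $V_m\otimes\mathscr{O}$. By \eqref{eq:S}, Clifford multiplication is horizontal for the connection on $F^\perp/F$ induced by the diagonal action on $H'\otimes\mathscr{O}$. The lattice $L$ is flat for this connection, because $\mathfrak{sp}(H')$ moves $F$ and $L$ through its linear action on $H'$ \cite{ADC}.

It follows that the projective monodromy of $\mathbb{V}(V_m)$ is the action of $\Sp(2g,\Z)$ on the spinor module of $\C^{2g}\otimes E$. This module is $\bigwedge(\C^{2g}\otimes\langle u_1,\dots,u_m\rangle)$. Since $G_g$ is perfect, the projective monodromy determines the monodromy.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:monodromy}, the module is semisimple, and each irreducible summand has monodromy $U\otimes\pi$ for unique $U$ and $\pi$. Lemma \ref{lem:orbit} with $k=g-4$ shows that $\pi$ has Howe rank at most $g-4$. By Theorem \ref{thm:howe}, one has $\pi\cong\Theta(D,\sigma)$ for a unique pair $(D,\sigma)$.

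Every fundamental representation of $\Sp(2g,\C)$ occurs in $\bigwedge\C^{2g}$. So $U$ is a summand of the monodromy of $\mathbb{V}(V_m)$ for some $m$. Choose $\Gamma$ with discriminant form $D$. Then $U\otimes\pi$ is a summand of the monodromy of $\mathbb{V}(V_m)\otimes\mathbb{T}_\Gamma$. The action of $z$ shows that the two central charges have the same parity. Tensoring with a power of $\Lambda$ makes them equal, without changing the monodromy.
\end{proof}

\subsection{Factorization}

\begin{proof}[Proof of Theorem \ref{thm:fact}]
Let $\pi_g$ be the monodromy of $\mathscr{E}_g$, and let $n:=\dim\pi_1$. Then $\dim\pi_g=n^g$. For $g\geq3$, the representation $\pi_g$ has finite image, as it is unitary.

Fix $r$ with $2^r>n$. By Lemma \ref{lem:orbit}, for all large $s$ the Howe rank of $\pi_{r+s}$ is at most $r$. Apply Proposition \ref{prop:top} to a top form of $\pi_{r+s}$. By factorization, $W=\pi_r[Q_0]\otimes\pi_s$. Hence the character of $\pi_s$ is proportional to that of $\omega_D$ in genus $s$, where $D=D_{Q_0}$. By restriction, the same holds in every genus $g\leq s$.

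The spectrum of $\pi_r$ is finite, so one $D$ occurs for infinitely many $s$. Therefore, for all $g$, the character of $\pi_g$ is $a^g$ times that of $\omega_D$, where $a:=n/|D|$. For large $g$, the representation $\Theta(D,\mathrm{triv})$ has multiplicity one in $\omega_D$. So $a^g$ is an integer, and hence so is $a$. Finally, $D$ is determined by the top forms of $\pi_g$ for large $g$.
\end{proof}

\section{Singular modular forms}\label{sec:singular}

Here we run the argument of Proposition \ref{prop:old} on Fourier coefficients. Throughout, $0\leq k<g$.

\subsection{Theta series}
The group $G_g$ acts on holomorphic functions on $\mathcal{H}_g$ by $\gamma\cdot f:=f|\gamma^{-1}$, with the slash operator of weight $k/2$. The space $\mathsf{M}_k$ consists of the functions fixed by a subgroup of finite index. We say that $f$ has \emph{level $M$} if all its translates under $G_g$ are fixed by all $n(MS)$. For even $k$, this means that $f$ is modular for the principal congruence subgroup of level $M$ \cite{Me}.

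Each $f\in\mathsf{M}_k$ has an expansion $f=\sum_Ta(T)\,\ee(\tr T\tau)$ over positive semidefinite rational matrices $T$ with bounded denominators. We view $T$ as a quadratic form on $\Z^g$. The corresponding term is an eigenvector of $N_g$ for the form $-T$ modulo $\Z$, and the $T$-th coefficient of $m(A)f$ is $a(T\circ A)$. We use the classical fact that forms of weight less than $g/2$ are singular: $a(T)=0$ for positive definite $T$ \cite{Re,Fr}.

For a map $\xi$ from $\Z^g$ to a Euclidean space, let $T_\xi(v):=\frac12|\xi(v)|^2$. For a positive definite even lattice $\Gamma$ of rank $k$ and $x\in(\Gamma^*/\Gamma)^g$, set
\[
\theta_{\Gamma,x}:=\sum_\xi\ee(\tr T_\xi\tau),
\]
where $\xi\colon\Z^g\to\Gamma^*$ runs over the lifts of $x$. By the theta transformation formula, $\delta_x\mapsto\theta_{\Gamma,x}$ is a $G_g$-equivariant map $\omega_{\overline{D}_\Gamma}\to\mathsf{M}_k$, and it is invariant under $\Aut\Gamma$. Its composition with $\iota_H$ is the analogous map for the overlattice of $\Gamma$ defined by $H$.

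Call $(\Gamma,x)$ a \emph{generating pair of order $n$} if $|\Gamma^*/\Gamma|=n$ and $x$ is onto. For fixed $n$, there are finitely many such pairs up to isometry. By Lemma \ref{lem:transitive}, $x$ has a lift $\xi$ which maps onto $\Gamma^*$. We call any such $T_\xi$ an \emph{extremal index} of $(\Gamma,x)$.

All dual lattices involved have covolume $n^{-1/2}$, so an isometric embedding between two of them is onto. Hence, among the generating pairs of order $n$,
\begin{equation}\label{eq:diag}
\begin{gathered}
\text{an extremal index of $(\Gamma,x)$ occurs in $\theta_{\Gamma',x'}$}\\
\text{if and only if $(\Gamma',x')\cong(\Gamma,x)$.}
\end{gathered}
\end{equation}

\subsection{Generators and relations}

\begin{proposition}\label{prop:span}
The theta series $\theta_{\Gamma,x}$ span $\mathsf{M}_k$.
\end{proposition}

\begin{proof}
Let $\pi\subset\mathsf{M}_k$ be irreducible, with a top form $Q$ of order $n$. Let $\mathcal{W}$ be the sum of $\pi$ and of the span of all $\theta_{\Gamma,x}$ with $|\Gamma^*/\Gamma|=n$. Then $Q$ is a top form of $\mathcal{W}$. By singularity one has $r(Q)<g$, so $D_Q$ is nondegenerate. It is enough to show that $\mathcal{W}[Q]$ is spanned by theta series.

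First we show that every nonzero $f\in\mathcal{W}[Q]$ has a nonzero coefficient at an extremal index of order $n$. Each index occurring in $f$ is $T_\xi$ for a surjection $\xi$ from $\Z^g$ onto a Euclidean lattice $E$ of rank less than $g$. Choose one for which the rank $\ell$ of $E$ is maximal and, subject to this, the covolume of $E$ is minimal. This is possible since the denominators are bounded. The lattice $\Gamma:=\xi(\rad Q)$ is even, $E\subset\Gamma^*$, and $E/\Gamma\cong D_Q$. After a change of basis, we may assume $\xi_g=0$.

Consider an index of $f$ with the same restriction $T_0$ to $\Z^{g-1}$ as $T_\xi$. By maximality of $\ell$, it equals $T_{\xi^y}$ for a unique $y\in E\otimes\Q$, where $\xi^y:=(\xi_1,\dots,\xi_{g-1},y)$. By minimality of the covolume, $y\in E$. Since $T_{\xi^y}\equiv T_\xi$ modulo $\Z$ as quadratic forms, $y\in\Gamma$. Conversely, Proposition \ref{prop:top}(ii) gives $a(T_{\xi^y})=a(T_\xi)$ for all $y\in\Gamma$. So the Fourier--Jacobi coefficient of $f$ of index $T_0$ is $a(T_\xi)\,\vartheta_\Gamma$, where
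\[
\vartheta_\Gamma:=\sum_{y\in\Gamma}\ee\Big(\tfrac12|y|^2\,\tau_{gg}+\sum_{i<g}(\xi_i,y)\,\tau_{ig}\Big).
\]

By Poisson summation, the same coefficient of $f|w_g$ is a nonzero multiple of $\tau_{gg}^{(\ell-k)/2}\,\vartheta_{\Gamma^*}$. As $f|w_g$ is periodic in $\tau_{gg}$, one has $\ell=k$. Moreover, $-T_{\xi^y}$ modulo $\Z$ is in the spectrum of $\mathcal{W}$ for every $y\in\Gamma^*$. Lemma \ref{lem:order}(ii), applied to $\overline{D}_\Gamma$, gives $E=\Gamma^*$. Thus $T_\xi$ is extremal of order $n$.

Next, let $(\Gamma,x)$ be a generating pair inducing $Q$. Two lifts $\xi,\xi'$ of $x$ onto $\Gamma^*$ differ by an element of $K_Q$, by Lemma \ref{lem:transitive}. In a basis with $\xi_g=0$, Lemma \ref{lem:K}(i) gives $a(T_{\xi'})=a(T_\xi)$. So an element $f\in\mathcal{W}[Q]$ has the same coefficient at all extremal indices of $(\Gamma,x)$.

By \eqref{eq:diag}, we can subtract from $f$ a combination of theta series in $\mathcal{W}[Q]$ so that all extremal coefficients of order $n$ vanish. The difference is zero by the first part.
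\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
The old part of $\omega_{\overline{D}_\Gamma}$ maps to theta series of proper overlattices. So the map is onto, by Proposition \ref{prop:span} and induction on $|\Gamma^*/\Gamma|$.

Suppose the kernel contains an irreducible representation $\pi$, with top form $Q$. By Proposition \ref{prop:old}, $\pi$ projects nontrivially only to summands with $|\Gamma^*/\Gamma|=|Q|$. In these summands, the eigenspace for $Q$ is supported on generating tuples. A nonzero vector of $\pi[Q]$ thus gives a nontrivial relation among the theta series of pairwise non-isometric generating pairs of the same order. This contradicts \eqref{eq:diag}.

Finally, every constituent of $\omega_D^{\new}$ has in its spectrum a form $q\circ x$ with $x$ onto. So all $n(MS)$ act trivially on it if and only if $Mq=0$. This gives the statement on levels.
\end{proof}

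\section{Final remarks}\label{sec:final}

\subsection{Coinvariants on curves}
Consider a projectively flat bundle on $\mathcal{M}_g$ whose projective monodromy is trivial on the Torelli group. For $g\geq4$, the group $\widehat{G}_g$ is the universal central extension of $\Sp(2g,\Z)$. So this projective monodromy comes from a twisted $\mathscr{D}$-module on $\mathcal{A}_g$, and Theorem \ref{thm:main} describes it whenever the rank is in the stated range. This applies to bundles of coinvariants of any vertex algebra, with no semisimplicity hypothesis on its modules.

\subsection{What remains open}
Our proof of exhaustion does not cover the Howe ranks $g-3$, $g-2$, and $g-1$, where the ratio \eqref{eq:ratio} can be too small for Lemma \ref{lem:average}. Theorems \ref{thm:howe}(i) and \ref{thm:singular} do not use that lemma, and they hold in the whole singular range.

Also, we have classified the possible bundles, but we have not produced the Lie algebra of outgoing states for lattice vertex algebras sought in \cite{T2}. Theorem \ref{thm:main} restricts what its coinvariants could be. It would be natural to look for a similar classification on the universal abelian variety, where $G_g$ is replaced by a Jacobi group.

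\begin{thebibliography}{BMS}

\bibitem[ADC]{ADC} E.~Arbarello and C.~De Concini, \emph{Abelian varieties, infinite-dimensional Lie algebras, and the heat equation}, Proc. Sympos. Pure Math. \textbf{53} (1991), 1--31.

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor, and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem[BM]{BM} D.~Belov and G.~Moore, \emph{Classification of abelian spin Chern--Simons theories}, arXiv:hep-th/0505235.

\bibitem[Bu]{Bu} M.~Burger, \emph{Kazhdan constants for $\mathrm{SL}(3,\mathbb{Z})$}, J. Reine Angew. Math. \textbf{413} (1991), 36--67.

\bibitem[DGT]{DGT} C.~Damiolini, A.~Gibney, and N.~Tarasca, \emph{On factorization and vector bundles of conformal blocks from vertex algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).

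\bibitem[De]{De} P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris \textbf{287} (1978), 203--208.

\bibitem[Fr]{Fr} E.~Freitag, \emph{Singular modular forms and theta relations}, Lecture Notes in Math. \textbf{1487}, Springer, 1991.

\bibitem[GLT]{GLT} R.~Guralnick, M.~Larsen, and P.~H.~Tiep, \emph{Character levels and character bounds for finite classical groups}, Invent. Math. \textbf{235} (2024).

\bibitem[GH]{GH} S.~Gurevich and R.~Howe, \emph{Small representations of finite classical groups}, arXiv:1609.01276.

\bibitem[H1]{H1} R.~Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in: Harmonic analysis and group representations, Liguori, 1982, 223--331.

\bibitem[H2]{H2} R.~Howe, \emph{Automorphic forms of low rank}, Lecture Notes in Math. \textbf{880}, Springer, 1981, 211--248.

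\bibitem[Li]{Li} J.-S.~Li, \emph{On the classification of irreducible low rank unitary representations of classical groups}, Compositio Math. \textbf{71} (1989), 29--48.

\bibitem[Ma]{Ma} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Me]{Me} J.~Mennicke, \emph{Zur Theorie der Siegelschen Modulgruppe}, Math. Ann. \textbf{159} (1965), 115--129.

\bibitem[MG]{MG} F.~Montealegre-Mora and D.~Gross, \emph{Rank-deficient representations in the theta correspondence over finite fields arise from quantum codes}, Represent. Theory \textbf{25} (2021), 193--223.

\bibitem[Ni]{Ni} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. \textbf{14} (1980), 103--167.

\bibitem[NW]{NW} A.~Nobs and J.~Wolfart, \emph{Die irreduziblen Darstellungen der Gruppen $\mathrm{SL}_2(\mathbb{Z}_p)$, insbesondere $\mathrm{SL}_2(\mathbb{Z}_2)$. II}, Comment. Math. Helv. \textbf{51} (1976), 491--526.

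\bibitem[Re]{Re} H.~L.~Resnikoff, \emph{Automorphic forms of singular weight are singular forms}, Math. Ann. \textbf{215} (1975), 173--193.

\bibitem[Sh]{Sh} Y.~Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES \textbf{90} (1999), 145--168.

\bibitem[T1]{T1} N.~Tarasca, \emph{Coinvariants of metaplectic representations on moduli of abelian varieties}, arXiv preprint, 2023.

\bibitem[T2]{T2} N.~Tarasca, \emph{Heisenberg vertex algebras and abelian varieties}, arXiv:2604.00103.

\bibitem[We]{We} A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964), 143--211.

\end{thebibliography}

\end{document}
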